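\documentclass[10pt,twoside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}
\def\Xint#1{\mathchoice
  {\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}%
  {\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}
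\def\dashint{\Xint-}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity for reaction--diffusion systems]{Partial and eventual regularity for entropy-dissipating reaction--diffusion systems with arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Renormalised solutions of entropy-dissipating reaction--diffusion systems in $n$ space dimensions are shown to be H\"older continuous outside a closed set of parabolic dimension at most $n$. No growth condition is imposed on the reaction rates and the diffusion coefficients are only measurable, so mass-action kinetics of every order are covered. For rates of order $\nu$ the bound improves to $n-\frac{2}{\nu-1}$. Under no-flux conditions these results extend to the boundary, and every solution is uniformly bounded after a finite time.
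\end{abstract}

\maketitle

\section{Introduction}

We study the regularity of non-negative solutions $u=(u_1,\dots,u_N)$ to systems of the form
\begin{equation}\label{eq:system}
  \partial_t u_i-\Div(A_i\nabla u_i)=R_i(u)\quad\text{in }\Omega\times(0,T),\qquad 1\le i\le N,
\end{equation}
where $\Omega\subset\R^n$ is a domain and $u_i$ is the concentration of a chemical species $X_i$. The basic example is a reversible reaction $\sum m_iX_i\rightleftharpoons\sum m_i'X_i$ with mass-action kinetics, for which $R_i(u)=(m_i'-m_i)(k_+u^m-k_-u^{m'})$ in multi-index notation. This system, and more generally that of any complex balanced network (see \cite{DFT17}), dissipates an \emph{entropy}
\begin{equation}\label{eq:entropy}
  \cE(u)=\sum_{i=1}^N\left(u_i(\log u_i+\mu_i-1)+e^{-\mu_i}\right)\ge0 .
\end{equation}

If the $A_i$ differ there is no maximum principle, and whether solutions stay bounded is a long-standing question, surveyed by \textsc{Pierre} \cite{Pierre10}. Control of the total mass does not suffice, by the examples of \textsc{Pierre \& Schmitt} \cite{PS97}. Using the entropy, \textsc{Goudon \& Vasseur} \cite{GV10} proved boundedness for cubic rates when $n=1$ and for quadratic rates when $n=2$. They also estimated the dimension of the singular set for quadratic rates when $n\ge3$. For constant diffusion coefficients, quadratic and slightly superquadratic rates are now known to give smooth solutions in all dimensions, by the works of \textsc{Caputo, Goudon, \& Vasseur} \cite{CGV19}, \textsc{Souplet} \cite{Souplet18} and \textsc{Fellner, Morgan, \& Tang} \cite{FMT20}. Higher orders have been treated under further conditions, such as nearly equal diffusion coefficients \cite{CDF14} or a triangular structure \cite{Pierre10}.

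For reactions of general order the entropy does not even show that $R(u)$ is integrable. \textsc{Fischer} \cite{Fischer15} overcame this by constructing global \emph{renormalised solutions}, and he proved in \cite{Fischer17} that these agree with a strong solution as long as one exists. \textsc{Fellner \& Tang} \cite{FT18} showed that they converge to equilibrium in $\LL^1$ for a large class of networks. Their regularity has remained open. To our knowledge it was not known for $n\geq2$ whether such a solution has to be bounded near any point after the first blow-up time, nor whether it becomes regular for large times. We answer both questions affirmatively.

For systems, the usual substitute for full regularity is \emph{partial regularity}. See \cite{GG73,DM05} for parabolic systems, \cite{CKN82} for the Navier--Stokes equations, and \cite{DKMS26} for recent progress on variational problems. Closest to our setting are \cite{GV10} and the work of \textsc{Braukhoff, Raithel, \& Zamponi} \cite{BRZ22} on bounded solutions of cross-diffusion systems with an entropy. Here boundedness is the very point at issue.

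\subsection{Hypotheses and main results}

Our conventions are collected in Section \ref{sec:notation}. In particular $|v|=\sum_i|v_i|$ for $v\in\R^N$, and $Q_r(z)$ is the parabolic cylinder centred at $z$.

\begin{hyp}\label{hyp}
Let $n,N\ge1$. We assume the following throughout.
\begin{enumerate}[label=(H\arabic*)]
  \item\label{H1} Each $A_i=A_i(x,t)\in\R^{n\times n}$ is measurable, and there is $\Lambda\ge1$ such that $A_ie\cdot e\ge\Lambda^{-1}|e|^2$ and $|A_ie|\le\Lambda|e|$ for all $e\in\R^n$.
  \item\label{H2} $R\colon[0,\infty)^N\to\R^N$ is locally Lipschitz. We write $G(s)=\sup_{|v|\le s}|R(v)|$.
  \item\label{H3} There is $\mu\in\R^N$ such that $\sum_iR_i(v)(\log v_i+\mu_i)\le0$ for all $v\in(0,\infty)^N$.
\end{enumerate}
\end{hyp}

Nothing is assumed about the growth of $G$. Given a function $\xi$ of $N$ variables, we set
\begin{equation}\label{eq:JQ}
  J_\xi=\sum_i\partial_i\xi(u)A_i\nabla u_i,\qquad
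  \cQ_\xi=\sum_{i,j}\partial_i\partial_j\xi(u)\,A_i\nabla u_i\cdot\nabla u_j,
\end{equation}
where $\nabla u_i$ always stands for $2\sqrt{u_i}\,\nabla\sqrt{u_i}$.

\begin{defn}[\cite{Fischer15}]\label{def:ren}
A map $u\colon\Omega\times(0,T)\to[0,\infty)^N$ is a \emph{renormalised solution} if each $\sqrt{u_i}$ lies locally in $\LL^\infty_t\LL^2_x\cap\LL^2_t\WW^{1,2}_x$, and
\begin{equation}\label{eq:ren}
  \partial_t\xi(u)-\Div J_\xi+\cQ_\xi=D\xi(u)\cdot R(u)
\end{equation}
in distributions for every $\xi\in\CC^\infty([0,\infty)^N)$ such that $D\xi$ has compact support. It is a \emph{no-flux solution} if these local bounds hold up to $\partial\Omega$, and the weak form of \eqref{eq:ren} holds for all test functions in $\CC^\infty_c(\overline\Omega\times(0,T))$.
\end{defn}

Note that \ref{H3} forces $R_i(v)\ge0$ when $v_i=0$. Hence by \cite{Fischer15}, on a bounded Lipschitz domain there is a no-flux solution with $T=\infty$ for all non-negative initial data of finite entropy. Our results apply to every renormalised solution, however it is constructed.

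\begin{thm}[$\eps$-regularity theorem]\label{thm:eps}
There are $C=C(n,N,\Lambda)$ and $M_0=M_0(n,N,\Lambda,\mu)$ with the following property. If $u$ is a renormalised solution in $Q_r(z_0)$ and $M\ge M_0$ satisfies
\begin{equation}\label{eq:criterion}
  \dashint_{Q_r(z_0)}|u|\,\d z\le M,\qquad r^2\,G\big(M(\log M)^{2n+9}\big)\le M,
\end{equation}
then $|u|\le CM$ almost everywhere in $Q_{r/2}(z_0)$.
\end{thm}

Thus only the radius has to be small. We call a point \emph{singular} if $u$ is essentially unbounded in each of its neighbourhoods, and denote by $\Sigma$ the relatively closed set of such points.

\begin{thm}[Partial regularity]\label{thm:partial}
Let $u$ be a renormalised solution in $\Omega\times(0,T)$. Outside $\Sigma$ it is a locally H\"older continuous weak solution of \eqref{eq:system}, and it is smooth there if $R$ and the $A_i$ are smooth. Moreover
\begin{equation}\label{eq:sigma}
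  \Sigma=\Big\{z:\lim_{r\to0}\dashint_{Q_r(z)}|u|=\infty\Big\},
\end{equation}
and the following bounds hold for the parabolic Hausdorff dimension and measure.
\begin{enumerate}[label=(\alph*)]
  \item\label{it:a} We always have $\dim_{\cP}\Sigma\le n$.
  \item\label{it:b} Suppose $|R(v)|\le C(1+|v|)^\nu$ for some $\nu>1$, and put $d=n-\frac2{\nu-1}$. Then $\dim_{\cP}\Sigma\le d$ if $d\ge0$, and $\Sigma=\emptyset$ if $d<0$.
  \item\label{it:c} If in \ref{it:b} we have $d\ge0$ and $\sum_iR_i=0$, then $\cP^d(\Sigma)=0$.
\end{enumerate}
\end{thm}

The number $d$ is the scaling dimension of the dissipation $\int|\nabla\sqrt u|^2$ under the rescaling $r^{2/(\nu-1)}u(rx,r^2t)$, so \ref{it:c} is the counterpart of the theorem of \textsc{Caffarelli, Kohn, \& Nirenberg} \cite{CKN82}. For $d=0$ it says that $\Sigma$ is empty, and these are the two cases of low dimension found in \cite{GV10}.

\begin{thm}[Boundary and eventual regularity]\label{thm:eventual}
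Let $\Omega$ be a bounded Lipschitz domain and $u$ a no-flux solution in $\Omega\times(0,\infty)$.
\begin{enumerate}[label=(\roman*)]
  \item\label{it:i} Statements \ref{it:a}--\ref{it:c} hold for the set of singular points in $\overline\Omega\times(0,\infty)$.
  \item\label{it:ii} There is $T_*<\infty$ such that $u\in\LL^\infty(\Omega\times(T_*,\infty),\R^N)$.
  \item\label{it:iii} For each $\tau>0$ there is $\delta>0$, independent of $u$, such that we can take $T_*=\tau$ whenever $\int_\Omega\cE(u(x,t))\,\d x\le\delta$ for almost every $t>0$.
\end{enumerate}
\end{thm}

Since the entropy decreases in time, \ref{it:iii} concerns initial data close to the equilibrium $(e^{-\mu_i})_i$. Regularity for data which are $\LL^2$-close to equilibrium was obtained in \cite{CC17,Tang18}, under restrictions linking the order of the reaction to the dimension. No such restriction is needed here.

The proof follows the scheme which \textsc{Irving} \cite{Irving21} used for quasiconvex integrands of natural Orlicz growth, building on \textsc{Gmeineder \& Kristensen} \cite{GK19}. In that work the linearisation is controlled only on bounded sets. A Caccioppoli inequality for a shifted integrand takes care of large values, and the linearisation error, for which only an $\LL^1$ bound is used, is tested against the truncated solution of a dual problem. We carry this over with the entropy in the role of the integrand. In our case the dual solution is bounded by the maximum principle, and it is $u$ itself that we truncate.

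The main new ingredient is the \emph{shifted entropy} of Lemma \ref{lem:shifted}. It is quadratic near a given state and agrees with $\cE$, up to a constant, as soon as any one species is large. Hence large values of $R$ enter only through \ref{H3}. The idea of cutting off a relative entropy at high concentrations is due to \textsc{Fischer} \cite{Fischer17}, and entropies modified near vacuum appear in \cite{BRZ22}. Our cut-off acts on a bounded correction and so costs only logarithms, which is what gives the exponent $d$.

We do not decide whether $\Sigma$ can be non-empty, and we make no claim that the dimension bounds are attained.

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}

For $z_0=(x_0,t_0)$ we put $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2)$, omitting $z_0$ when it is the origin. These cylinders are the balls of the parabolic metric, whose Hausdorff measures and dimension are denoted by $\cP^s$ and $\dim_{\cP}$. Averages are written $(u)_Q=\dashint_Qu$. We use the Euclidean norm on $\R^n$ and the $\ell^1$ norm on $\R^N$, so that $v\mapsto|v|$ is linear on $[0,\infty)^N$. We also write
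\[
  \cD=\sum_i|\nabla\sqrt{u_i}|^2,\qquad \cD_1=\sum_i\frac{|\nabla u_i|^2}{1+u_i}.
\]
Fix a smooth non-decreasing $\sigma\colon\R\to[0,1]$ with $\sigma=0$ on $(-\infty,2]$ and $\sigma=1$ on $[3,\infty)$. Growth will be measured by
\[
  \varphi_0(s)=\min\{s^2,s\},\qquad \varphi(s)=\min\{s^2,s^{1+\frac2{n+4}}\},
\]
which are related by
\begin{equation}\label{eq:phi}
  \varphi(s)=s^{\frac4{n+4}}\,\varphi_0(s)^{\frac{n+2}{n+4}}.
\end{equation}
Constants $c,C>0$ may vary between occurrences, and $a\sim b$ means $ca\le b\le Ca$.

We recall the parabolic Sobolev inequality \cite[Chapter II]{LSU68}. For a bounded Lipschitz domain $B$ and a bounded interval $I$,
\begin{equation}\label{eq:sobolev}
  \int_{B\times I}|V|^{2+\frac4n}\le C\Big(\esssup_{t\in I}\int_B|V|^2\,\d x+\int_{B\times I}|\nabla V|^2\Big)^{1+\frac2n},
\end{equation}
and $C=C(n)$ if $B\times I=Q_\rho$ with $\frac12\le\rho\le1$. Taking $V=\sqrt{u_i}$ shows that renormalised solutions lie in $\LL^{1+2/n}_{\loc}$.

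Finally, if $u$ is a renormalised solution and $K,r>0$, then $K^{-1}u(x_0+rx,t_0+r^2t)$ is a renormalised solution of a system satisfying Hypotheses \ref{hyp} with the same $\Lambda$, and with
\begin{equation}\label{eq:scaling}
  \widetilde R(v)=r^2K^{-1}R(Kv),\qquad \widetilde\mu_i=\mu_i+\log K .
\end{equation}

\subsection{Local entropy inequalities}

We call $H\in\CC^\infty((0,\infty)^N)$ \emph{admissible} if $H-\cE$ is constant outside a bounded set, and the functions $H$, $\sqrt{v_i}\,\partial_iH$ and $\sqrt{v_iv_j}\,\partial_i\partial_jH$ extend continuously to $[0,\infty)^N$. Using these extensions, \eqref{eq:JQ} defines $J_H$ and $\cQ_H$ in terms of $u$ and the $\nabla\sqrt{u_i}$. With $C$ depending on $H$, we have
\begin{equation}\label{eq:admissible}
  |\cQ_H|\le C\cD,\qquad |J_H|+|\nabla H(u)|\le C(1+|u|)^{\frac12}\log(2+|u|)\,\cD^{\frac12},
\end{equation}
and $H(v)\sim|v|\log|v|$ for large $|v|$. In particular $H(u)$, $J_H$ and $\cQ_H$ are locally integrable. The next lemma is a local form of the entropy inequality in \cite{Fischer17}.

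\begin{lem}\label{lem:chain}
Let $u$ be a renormalised solution and $H$ be admissible. Suppose that $DH\cdot R\le k$ on $(0,\infty)^N$, where $k\ge0$ is continuous on $[0,\infty)^N$ and grows at most linearly. Then
\begin{equation}\label{eq:chain}
  \partial_tH(u)-\Div J_H+\cQ_H\le k(u)
\end{equation}
in distributions. For no-flux solutions in a bounded Lipschitz domain, the test functions need not vanish on $\partial\Omega$. If $\sum_iR_i=0$, then also $\partial_t|u|=\Div\sum_iA_i\nabla u_i$.
\end{lem}

\begin{proof}
For $\ell\ge2$ define $T_\ell$ by $T_\ell(s)=s$ for $s\le\ell$ and $T_\ell'(s)=1-\sigma(2\log s/\log\ell)$ for $s\ge\ell$. Then $0\le T_\ell'\le1$, and $T_\ell'=0$ on $[\ell^{3/2},\infty)$. Also $|T_\ell''(s)|\le C/(s\log s)$ for $s\ge\ell$.

For $0<\eps<1$ write $v^\eps=v+(\eps,\dots,\eps)$, and apply \eqref{eq:ren} with $\xi(v)=T_\ell(H(v^\eps))$. The support of $D\xi$ lies in a bounded set independent of $\eps$. On this set $|DH(v^\eps)|\le C_\ell\eps^{-1/2}$ and $|R(v)-R(v^\eps)|\le C_\ell\eps$, so
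\[
  D\xi(v)\cdot R(v)\le k(v^\eps)+C_\ell\eps^{\frac12}.
\]
On the left-hand side of \eqref{eq:ren} we write
\[
  \nabla u_i=2\sqrt{u_i+\eps}\;\Big(\frac{u_i}{u_i+\eps}\Big)^{\frac12}\nabla\sqrt{u_i},
\]
and recall that $\nabla\sqrt{u_i}=0$ almost everywhere on $\{u_i=0\}$. Letting $\eps\to0$, dominated convergence gives, with $H=H(u)$,
\[
  \partial_tT_\ell(H)-\Div\big(T_\ell'(H)J_H\big)+T_\ell'(H)\cQ_H+T_\ell''(H)J_H\cdot\nabla H\le k(u).
\]
For large $\ell$ we have $|J_H||\nabla H|\le C(H\log H)\,\cD$ on $\{H\ge\ell\}$, by \eqref{eq:admissible}. The last term on the left is therefore bounded by $C\cD\,\mathbf 1_{\{H\ge\ell\}}$, which tends to zero in $\LL^1_{\loc}$. Sending $\ell\to\infty$ proves \eqref{eq:chain}. The argument is unchanged up to the boundary.

If $\sum_iR_i=0$, take $\xi(v)=T_\ell(|v|)$. Then $D\xi\cdot R=0$ and $|\cQ_\xi|\le C\cD\,\mathbf 1_{\{|u|\ge\ell\}}$, and we again let $\ell\to\infty$.
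\end{proof}

\subsection{Linear parabolic estimates}

Let $A$ satisfy \ref{H1}. A function $h\in\LL^\infty_t\LL^2_x\cap\LL^2_t\WW^{1,2}_x$ is \emph{$A$-caloric} if it solves $\partial_th=\Div(A\nabla h)$ weakly. By the De Giorgi--Nash--Moser theorem (see \cite[Chapter III]{LSU68} and \cite[Chapter VI]{Lieberman96}), there are $\alpha\in(0,1)$ and $C$ depending on $n,\Lambda$ such that every $A$-caloric $h$ in $Q_{1/4}$ satisfies
\begin{equation}\label{eq:dgnm}
  \sup_{Q_\theta}|h-h(0)|\le C\theta^\alpha\int_{Q_{1/4}}|h|\qquad\text{for }0<\theta\le\tfrac18 .
\end{equation}
Weak solutions with a bounded right-hand side are likewise locally H\"older continuous.

We now give the duality estimate. Its use for $\LL^1$ data goes back to \textsc{Stampacchia} \cite{Stampacchia65}, and it replaces the dual problem of \cite{GK19,Irving21}.

\begin{prop}\label{prop:duality}
Let $y\in\LL^\infty(Q_{1/2})$ with $\nabla y\in\LL^2(Q_{1/2},\R^n)$ solve
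\[
  \partial_ty-\Div(A\nabla y)=f+\Div F\quad\text{in }Q_{1/2},
\]
where $f\in\LL^1(Q_{1/2})$ and $F\in\LL^2(Q_{1/2},\R^n)$. Then there is an $A$-caloric function $h$ in $Q_{1/4}$ such that
\[
  \int_{Q_{1/4}}|y-h|\le C(n,\Lambda)\big(\|f\|_{\LL^1(Q_{1/2})}+\|F\|_{\LL^2(Q_{1/2})}\big).
\]
\end{prop}

\begin{proof}
Choose $\eta\in\CC^\infty_c(Q_{1/2})$ with $0\le\eta\le1$ and $\eta=1$ on $Q_{1/4}$. Let $h$ be the energy solution in $Q_{1/2}$, with zero initial and lateral data, of
\[
  \partial_th-\Div(A\nabla h)=y\,\partial_t\eta-(A\nabla y+F)\cdot\nabla\eta-\Div(yA\nabla\eta).
\]
The right-hand side lies in $\LL^2_t\WW^{-1,2}_x$ and vanishes in $Q_{1/4}$, so $h$ exists and is $A$-caloric there. The function $w=\eta y-h\in\LL^2_t\WW^{1,2}_0(B_{1/2})$ vanishes for $t$ near $-\frac14$ and solves
\[
  \partial_tw-\Div(A\nabla w)=\eta f+\Div(\eta F).
\]
Let $q$ be the energy solution of the dual problem
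\[
  -\partial_tq-\Div(A^{T}\nabla q)=\mathbf 1_{Q_{1/4}}\sgn w\quad\text{in }Q_{1/2},
\]
with zero terminal and lateral data. Then $q=0$ for $t>\frac1{16}$. The maximum principle gives $|q|\le1$, and the energy estimate gives $\|\nabla q\|_{\LL^2}\le C$.

Test the equation for $w$ with a time mollification $q_\eps$ of $q$. This is permitted as $q_\eps$ is bounded, and no terms arise at the initial or final time. Since $\partial_tq\in\LL^2_t\WW^{-1,2}_x$, we have $\int w\,\partial_tq_\eps\to\langle\partial_tq,w\rangle$, while $\int\eta fq_\eps\to\int\eta fq$ by dominated convergence. Hence
\[
  \int_{Q_{1/4}}|w|=\int_{Q_{1/2}}\eta fq-\eta F\cdot\nabla q\le\|f\|_{\LL^1}+C\|F\|_{\LL^2},
\]
and $w=y-h$ in $Q_{1/4}$.
\end{proof}

\section{Proof of the regularity theorems}

In view of \eqref{eq:scaling}, up to and including Proposition \ref{prop:normalised} we assume that the system is \emph{normalised}, in the sense that
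\begin{equation}\label{eq:normalised}
  3\le\mu_i\le L\qquad\text{for all }i.
\end{equation}
For a large number $\Gamma_0$, to be fixed in Lemma \ref{lem:decay}, we set
\[
  \Gamma=\Gamma_0L^{n+4},\qquad\beta=G(3\Gamma).
\]
In this part the constants $c,C$ depend only on $n,N,\Lambda$. It is important that they are independent of $L$, $\Gamma_0$ and $R$.

\subsection{Caccioppoli inequality of the second kind}

We first construct the analogue of a shifted integrand.

\begin{lem}[Shifted entropy]\label{lem:shifted}
Let $\Gamma_0$ be sufficiently large in terms of $n,N,\Lambda$. Then for each $a\in[0,1]^N$ there is an admissible $H$ such that
\begin{gather}
  c\,\varphi_0(|v-a|)\le H(v)\le CL\,\varphi(|v-a|),\label{eq:Hsize}\\
  DH(v)\cdot R(v)\le CL\beta\,|v-a|\label{eq:Hreaction}
\end{gather}
for all $v\in(0,\infty)^N$, and such that every renormalised solution satisfies almost everywhere
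\begin{equation}\label{eq:Hdiffusion}
  \cQ_H\ge c\,\cD_1,\qquad |J_H|^2\le CL^2\varphi(|u-a|)\,\cQ_H .
\end{equation}
\end{lem}

\begin{proof}
Define $\psi_i$ on $[0,\infty)$ by $\psi_i(a_i)=0$ and
\[
  \psi_i'(s)=(1-\sigma(s))(s-a_i)+\sigma(s)(\log s+\mu_i).
\]
Since $\mu_i\ge3$, we have $\log s+\mu_i\ge s-a_i$ on $[2,3]$. Therefore
\begin{equation}\label{eq:psi}
  \psi_i''(s)\ge\frac1{1+s},\qquad|\psi_i'(s)|\le CL\log(1+|s-a_i|).
\end{equation}
As $\psi_i'(a_i)=0$, it follows that
\begin{equation}\label{eq:psi2}
  c\,\varphi_0(|s-a_i|)\le\psi_i(s)\le CL\varphi(|s-a_i|),\qquad(1+s)\psi_i'(s)^2\le CL^2\varphi(|s-a_i|).
\end{equation}
Next define $g_i$ by $g_i'(s)=\log s+\mu_i-\psi_i'(s)$ and $g_i(3)=0$. Then $g_i=0$ on $[3,\infty)$, and
\begin{equation}\label{eq:g}
  |g_i(s)|+\sqrt s\,|g_i'(s)|\le CL .
\end{equation}
Put $g(v)=\sum_ig_i(v_i)$ and $\zeta(s)=\sigma(s/\Gamma)$, and let
\[
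  H(v)=\sum_i\psi_i(v_i)+\zeta(|v|)^2g(v).
\]
For $|v|\ge3\Gamma$ we have $DH=D\cE$. Since $g_i(s)-s\log s$ is smooth up to $s=0$, we see that $H$ is admissible. The derivatives of $\zeta^2$ are supported in $[2\Gamma,3\Gamma]$ and satisfy
\[
  |(\zeta^2)'|\le C\zeta/\Gamma,\qquad|(\zeta^2)''|\le C/\Gamma^2 .
\]

Where $\zeta(|v|)\ne0$ we have $|v-a|\ge\Gamma$, and so $\sum_i\psi_i(v_i)\ge c\Gamma\ge2|g(v)|$ for large $\Gamma_0$. Thus \eqref{eq:Hsize} follows from \eqref{eq:psi2}. We also have
\[
  DH\cdot R=\zeta^2\sum_i(\log v_i+\mu_i)R_i+(1-\zeta^2)\sum_i\psi_i'R_i+(\zeta^2)'g\sum_iR_i .
\]
The first term is non-positive by \ref{H3}. The other two vanish for $|v|\ge3\Gamma$, and are bounded by $CL\beta|v-a|$ by \eqref{eq:psi} and \eqref{eq:g}. This proves \eqref{eq:Hreaction}.

The inequalities \eqref{eq:Hdiffusion} are algebraic in $u$ and the $\nabla\sqrt{u_i}$, so by continuity it suffices to check them when all $u_i>0$. We compute
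\[
  \partial_i\partial_jH=\delta_{ij}w_i+(\zeta^2)'(g_i'+g_j')+(\zeta^2)''g,\qquad
  w_i=(1-\zeta^2)\psi_i''+\frac{\zeta^2}{u_i}\ge\max\Big\{\frac1{1+u_i},\frac{\zeta^2}{u_i}\Big\}.
\]
Let $\cW=\sum_iw_i|\nabla u_i|^2$, so that $\cW\ge\cD_1$. The two lower bounds on $w_i$ and \eqref{eq:g} give
\begin{equation}\label{eq:two}
  |\nabla u_i|\le C(\Gamma\cW)^{\frac12}\ \text{ if }|u|\le3\Gamma,\qquad\zeta\,|g_i'|\,|\nabla u_i|\le CL\cW^{\frac12}.
\end{equation}
Consequently
\[
  \cQ_H\ge\Lambda^{-1}\cW-C\big(L\Gamma^{-\frac12}+L\Gamma^{-1}\big)\cW\ge\frac1{2\Lambda}\cW
\]
for large $\Gamma_0$, because $\Gamma\ge\Gamma_0L^2$. Finally $\partial_iH=\psi_i'+\zeta^2g_i'+(\zeta^2)'g$, so \eqref{eq:psi2} and \eqref{eq:two} yield
\[
  |J_H|\le CL\big(\varphi(|u-a|)^{\frac12}+\mathbf 1_{\{\zeta\ne0\}}\big)\cW^{\frac12}.
\]
Since $\varphi(|u-a|)\ge1$ where $\zeta\neq0$, the proof is complete.
\end{proof}

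\begin{lem}[Caccioppoli inequality]\label{lem:caccioppoli}
Let $u$ be a renormalised solution in $Q_1$, let $a\in[0,1]^N$, and put $\lambda=\dashint_{Q_1}|u-a|+\beta$. Then
\begin{equation}\label{eq:caccioppoli}
  \int_{Q_{1/2}}\varphi(|u-a|)+\cD_1\le CL^{n+4}\lambda^2 .
\end{equation}
\end{lem}

\begin{proof}
Write $\Theta(\rho)=\int_{Q_\rho}\varphi(|u-a|)$, which is finite for $\rho<1$ as $u\in\LL^{1+2/n}_{\loc}$. Given $\frac12\le\rho<\rho'\le\frac34$, choose $\eta\in\CC_c^\infty(Q_{\rho'})$ with $0\le\eta\le1$, $\eta=1$ on $Q_\rho$ and $|\nabla\eta|^2+|\partial_t\eta|\le C(\rho'-\rho)^{-2}$. We apply Lemma \ref{lem:chain} to the shifted entropy $H$, and test with $\eta^2$ times an approximation of $\mathbf 1_{\{t<t_1\}}$. By \eqref{eq:Hdiffusion},
\[
  2\eta|\nabla\eta||J_H|\le\tfrac12\eta^2\cQ_H+CL^2|\nabla\eta|^2\varphi(|u-a|).
\]
Together with \eqref{eq:Hsize} and \eqref{eq:Hreaction}, this gives
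\begin{equation}\label{eq:energy}
  \esssup_{|t|<\rho^2}\int_{B_\rho}\varphi_0(|u-a|)\,\d x+\int_{Q_\rho}\cD_1\le\frac{CL^2}{(\rho'-\rho)^2}\big(\Theta(\rho')+\lambda^2\big)=:X .
\end{equation}
The functions $V_i=\sqrt{1+u_i}-\sqrt{1+a_i}$ satisfy $\sum_iV_i^2\sim\varphi_0(|u-a|)$ and $4\sum_i|\nabla V_i|^2=\cD_1$. Hence \eqref{eq:sobolev} implies $\int_{Q_\rho}\varphi_0(|u-a|)^{1+2/n}\le CX^{1+2/n}$. Using \eqref{eq:phi} with the inequalities of H\"older and Young, we obtain
\[
  \Theta(\rho)\le C\lambda^{\frac4{n+4}}X^{\frac{n+2}{n+4}}\le\frac12\Theta(\rho')+\frac{CL^{n+2}}{(\rho'-\rho)^{n+2}}\lambda^2 .
\]
As this holds for all $\frac58\le\rho<\rho'\le\frac34$, the iteration lemma \cite[Lemma 6.1]{Giusti03} removes the first term and gives $\Theta(\frac58)\le CL^{n+2}\lambda^2$. We conclude by inserting this into \eqref{eq:energy} with $\rho=\frac12$ and $\rho'=\frac58$.
\end{proof}

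\subsection{Caloric approximation}

We cannot linearise the equation for $u_i$ itself, since $R_i(u)$ need not be integrable. We therefore truncate $u_i-a_i$ at height one and cut off the other species at height $\Gamma$. This produces an error in $\LL^1$ which is quadratic in $\lambda$, and a flux in $\LL^2$ which is small because $\Gamma$ is large.

\begin{lem}[Caloric approximation]\label{lem:approx}
In the setting of Lemma \ref{lem:caccioppoli} there is $h=(h_1,\dots,h_N)$, with $h_i$ being $A_i$-caloric in $Q_{1/4}$, such that
\begin{equation}\label{eq:approx}
  \int_{Q_{1/4}}|u-a-h|\le C\big(L^{n+4}\lambda+\Gamma_0^{-\frac12}\big)\lambda+C\beta .
\end{equation}
\end{lem}

\begin{proof}
Let $S(s)=s\,(1-\sigma(|s|+1))$, so that $S(s)=s$ for $|s|\le1$ and $S(s)=0$ for $|s|\ge2$. Let $\chi(s)=1-\sigma(s/\Gamma)$. Fix $i$, and set
\[
  \xi(v)=S(v_i-a_i)\,\chi(|v|),\qquad y=\xi(u).
\]
Then $y$ is bounded and $\nabla y=\sum_j\partial_j\xi(u)\nabla u_j\in\LL^2(Q_{1/2},\R^n)$. By \eqref{eq:ren},
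\[
  \partial_ty-\Div(A_i\nabla y)=f+\Div F,
\]
where
\[
  f=D\xi(u)\cdot R(u)-\cQ_\xi,\qquad F=S(u_i-a_i)\,\chi'(|u|)\sum_j(A_j-A_i)\nabla u_j .
\]
On the support of $\xi$ we have $u_i\le3$ and $|u|\le3\Gamma$. Thus $|\nabla u_i|^2\le4\cD_1$ and $|\nabla u_j|^2\le C\Gamma\cD_1$ there for all $j$. Since $|\chi'|\le C\Gamma^{-1}$ and $|\chi''|\le C\Gamma^{-2}$, we find
\[
  |f|\le C\beta+C\big(1+\Gamma^{-\frac12}+\Gamma^{-1}\big)\cD_1,\qquad|F|^2\le C\Gamma^{-1}\cD_1 .
\]
Proposition \ref{prop:duality} and Lemma \ref{lem:caccioppoli} now provide an $A_i$-caloric $h_i$ with
\[
  \int_{Q_{1/4}}|y-h_i|\le C\beta+CL^{n+4}\lambda^2+C\big(\Gamma^{-1}L^{n+4}\big)^{\frac12}\lambda,
\]
and $\Gamma^{-1}L^{n+4}=\Gamma_0^{-1}$. Finally $y=u_i-a_i$ where $|u-a|\le1$, while $|y|\le|u_i-a_i|$ everywhere. Hence $|u_i-a_i-y|\le2\varphi(|u-a|)$, and we conclude by using \eqref{eq:caccioppoli} once more.
\end{proof}

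\subsection{Excess decay estimate}

Both estimates are expressed in $\LL^1$, so we work with the excess
\[
  \mathrm E(z,r)=\dashint_{Q_r(z)}|u-(u)_{Q_r(z)}| .
\]

\begin{lem}[Excess decay estimate]\label{lem:decay}
There are $\theta\in(0,\frac18]$, $\eps_1>0$, $C_1\ge1$ and a choice of $\Gamma_0$, all depending only on $n,N,\Lambda$, such that the following holds. If $u$ is a renormalised solution in $Q_r(z)$ with $|(u)_{Q_r(z)}|\le1$ and $\mathrm E(z,r)+r^2\beta\le\eps_1L^{-n-4}$, then
\[
  \mathrm E(z,\theta r)\le\tfrac12\mathrm E(z,r)+C_1r^2\beta .
\]
\end{lem}

\begin{proof}
By \eqref{eq:scaling} with $K=1$ we may take $Q_r(z)=Q_1$. Apply Lemma \ref{lem:approx} with $a=(u)_{Q_1}$, so that $\lambda=\mathrm E(0,1)+\beta$. Write $\kappa=\eps_1+\Gamma_0^{-1/2}$, and assume $\kappa\le1$. Then \eqref{eq:approx} gives $\int_{Q_{1/4}}|h|\le C\lambda$, and by \eqref{eq:dgnm},
\[
  \mathrm E(0,\theta)\le2\,\dashint_{Q_\theta}|u-a-h(0)|\le C\theta^\alpha\lambda+C\theta^{-n-2}(\kappa\lambda+\beta).
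\]
First choose $\theta$ such that $C\theta^\alpha\le\frac14$, and then $\eps_1$ and $\Gamma_0$ such that $C\theta^{-n-2}\kappa\le\frac14$.
\end{proof}

\begin{prop}\label{prop:normalised}
There is $\eps=\eps(n,N,\Lambda)>0$ such that the following holds under \eqref{eq:normalised}. If $u$ is a renormalised solution in $Q_1$ and
\[
  \lambda_0:=\dashint_{Q_1}|u|+\beta\le\eps L^{-n-4},
\]
then $|u|\le C\lambda_0$ almost everywhere in $Q_{1/2}$.
\end{prop}

\begin{proof}
Let $z\in Q_{1/2}$ and $r_j=\theta^j/2$, and put
\[
  e_j=\mathrm E(z,r_j)+4C_1r_j^2\beta,\qquad b_j=|(u)_{Q_{r_j}(z)}| .
\]
Then $e_0+b_0\le C\lambda_0$ and $b_{j+1}\le b_j+\theta^{-n-2}e_j$. By Lemma \ref{lem:decay} we have $e_{j+1}\le\frac12e_j$ whenever $b_j\le1$ and $e_j\le\eps_1L^{-n-4}$. If $\eps$ is small, it follows by induction that these conditions hold for all $j$, with
\[
  e_j\le2^{-j}e_0,\qquad b_j\le b_0+2\theta^{-n-2}e_0\le C\lambda_0 .
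\]
At Lebesgue points $b_j\to|u(z)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $C_2=\max\{1,2(n+7)^{n+4}/\eps\}$, and set
\[
  K=C_2M(\log M)^{n+4},\qquad L=(n+7)\log M .
\]
If $M_0\ge\max\{C_2,e^{3+|\mu|}\}$, then $\log M\le\log K\le(n+6)\log M$, and hence $3\le\mu_i+\log K\le L$. So the system for $\widetilde u(x,t)=K^{-1}u(x_0+rx,t_0+r^2t)$ is normalised. Enlarging $M_0$, we also have
\[
  3\Gamma K=3\Gamma_0(n+7)^{n+4}C_2\,M(\log M)^{2n+8}\le M(\log M)^{2n+9}.
\]
By \eqref{eq:scaling} and \eqref{eq:criterion}, the number $\lambda_0$ associated to $\widetilde u$ is at most $2M/K\le\eps L^{-n-4}$. Proposition \ref{prop:normalised} gives $|\widetilde u|\le CM/K$ in $Q_{1/2}$, which is the claim.
\end{proof}

\subsection{The size of the singular set}

It remains to control the averages of $u$ by the dissipation. The usual parabolic Poincar\'e inequality is unavailable, as the reaction may change spatial averages arbitrarily fast. We use instead the one-sided control in time which is provided by the entropy.

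\begin{lem}\label{lem:averages}
Let $u$ be a renormalised solution in a neighbourhood of $z$. Put $r_j=2^{-j}$ and $D_j=r_j^{-n}\int_{Q_{r_j}(z)}\cD$. There are $j_0\ge1$ and $C$, which may depend on $u$ and $z$, such that
\begin{equation}\label{eq:averages}
  \Big(\dashint_{Q_{r_j}(z)}|u|\Big)^{\frac12}\le C+C\sum_{i=j_0}^ji\,D_i^{\frac12}\qquad\text{for all }j>j_0 .
\end{equation}
If $\sum_iR_i=0$, the same holds without the factor $i$.
\end{lem}

\begin{proof}
Take $z=0$, and choose $j_0$ such that $Q_{r_{j_0}}$ is compactly contained in the domain of $u$. Fix $0\le\eta\in\CC^\infty_c(B_1)$ with $\int\eta=1$ and $\eta\ge c$ on $B_{1/2}$. Write $I_j=(-r_j^2,r_j^2)$, and define
\[
  P_j(t)=r_j^{-n}\int\cE(u(x,t))\,\eta(x/r_j)\,\d x,\qquad X_j=r_j\,\dashint_{Q_{r_j}}|J_{\cE}|+|\nabla\cE(u)| .
\]
Lemma \ref{lem:chain} with $H=\cE$ and $k=0$ gives $\partial_t\cE(u)\le\Div J_{\cE}$. From this and the Poincar\'e inequality on time slices, we obtain
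\begin{equation}\label{eq:onesided}
  P_j(t)\le P_j(s)+CX_j\ \text{ for a.e.\ $s<t$ in $I_j$},\qquad\dashint_{I_j}|P_{j+1}-P_j|\,\d t\le CX_j .
\end{equation}
In particular $Y_j=\esssup_{I_{j+1}}P_j$ is finite. Apply the first inequality to $P_{j+1}$ with $t\in I_{j+2}$, and average over $s\in(-r_{j+1}^2,-r_{j+2}^2)$. Using the second inequality and $X_{j+1}\le CX_j$, we find
\begin{equation}\label{eq:Y}
  Y_{j+1}\le Y_j+CX_j .
\end{equation}
Since $|v|\le\cE(v)+C$, we also have
\begin{equation}\label{eq:uY}
  1+\dashint_{Q_{r_{j+1}}}|u|\le C(1+Y_j).
\end{equation}

To estimate $X_j$ we distinguish whether $|u|$ exceeds $2^{jn(n+2)}$ or not, which gives
\[
  (1+|u|)\log^2(2+|u|)\le Cj^2(1+|u|)+C2^{-j(n+2)}|u|^{1+\frac2n}.
\]
The average of the last term over $Q_{r_j}$ is bounded independently of $j$, because $u\in\LL^{1+2/n}_{\loc}$. By \eqref{eq:admissible}, the Cauchy--Schwarz inequality and \eqref{eq:uY}, we deduce for $j>j_0$ that
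\[
  X_j\le CjD_j^{\frac12}(1+Y_{j-1})^{\frac12}.
\]
Set $Z_j=1+\max_{j_0\le i\le j}Y_i$. Then \eqref{eq:Y} yields $Z_{j+1}\le Z_j+CjD_j^{1/2}Z_j^{1/2}$, and therefore $Z_{j+1}^{1/2}\le Z_j^{1/2}+CjD_j^{1/2}$. Summing and using \eqref{eq:uY} proves \eqref{eq:averages}.

If $\sum_iR_i=0$, we repeat the argument with $|u|$ in place of $\cE(u)$, using the last assertion of Lemma \ref{lem:chain}. The flux and the gradient are now bounded by $C|u|^{1/2}\cD^{1/2}$, so no factor $j$ appears.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
On an open set where $u$ is bounded, we can choose $\xi(v)=v_i$ on a neighbourhood of the range of $u$ in \eqref{eq:ren}. So $u_i$ solves a scalar equation with bounded right-hand side there, and is locally H\"older continuous. Smoothness for smooth data follows from Schauder theory.

If $\liminf_{r\to0}\dashint_{Q_r(z)}|u|<\infty$, then \eqref{eq:criterion} holds for some fixed $M\ge M_0$ and some small $r$, so $z\notin\Sigma$. The averages are clearly bounded when $z\notin\Sigma$, and \eqref{eq:sigma} follows.

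For $0\le s<n+2$ consider
\[
  S_s=\Big\{z:\limsup_{r\to0}r^{-s}\int_{Q_r(z)}\cD>0\Big\}.
\]
Since $\cD\in\LL^1_{\loc}$, we have $S_0=\emptyset$ and $\cP^s(S_s)=0$, by the usual Vitali covering argument (see \cite{CKN82}). If $z\notin S_s$, then $D_j=o(r_j^{s-n})$.

For \ref{it:a}, let $n<s<n+2$ and $z\notin S_s$. The sum in \eqref{eq:averages} is bounded, so $z\notin\Sigma$ by \eqref{eq:sigma}. Thus $\cP^s(\Sigma)=0$ for all such $s$.

For \ref{it:b}, let $0<\gamma<\gamma'<\frac2{\nu-1}$ with $\gamma\le n$, and let $z\notin S_{n-\gamma}$. For large $j$, Lemma \ref{lem:averages} gives
\[
  \dashint_{Q_{r_j}(z)}|u|\le Cj^2r_j^{-\gamma}\le r_j^{-\gamma'}=:M_j .
\]
Moreover
\[
  r_j^2M_j^{-1}G\big(M_j(\log M_j)^{2n+9}\big)\le Cj^{\nu(2n+9)}r_j^{2-\gamma'(\nu-1)}\to0 .
\]
So Theorem \ref{thm:eps} applies for large $j$, and $\Sigma\subset S_{n-\gamma}$. If $d\ge0$ we let $\gamma\nearrow\frac2{\nu-1}$, and if $d<0$ we take $\gamma=n$.

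For \ref{it:c}, put $\gamma=\frac2{\nu-1}$ and let $z\notin S_d$. The last part of Lemma \ref{lem:averages} gives $\dashint_{Q_{r_j}(z)}|u|=o(r_j^{-\gamma})$. Since $\sum_iR_i=0$, condition \ref{H3} is preserved if the same constant is added to every $\mu_i$. Hence all the rescaled systems \eqref{eq:scaling} can be normalised with one and the same $L=L(\mu)$, and so with the same $\Gamma$. Rescale around $z$ with $r=r_j$ and $K=\delta r_j^{-\gamma}$, where $\delta>0$. For large $j$ we have $K\ge1$, and then
\[
  \lambda_0=K^{-1}\dashint_{Q_{r_j}(z)}|u|+r_j^2K^{-1}G(3\Gamma K)\le\delta^{-1}o(1)+C\delta^{\nu-1},
\]
with $C$ independent of $\delta$ and $j$. Choosing $\delta$ small and then $j$ large, Proposition \ref{prop:normalised} shows that $z\notin\Sigma$. Thus $\Sigma\subset S_d$.
\end{proof}

\section{Extension to the boundary and to large times}

Throughout this section $\Omega$ is a bounded Lipschitz domain, and $u$ is a no-flux solution in $\Omega\times(0,\infty)$. As the coefficients $A_i$ are only required to be measurable, the boundary can be handled by reflection.

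After a rigid motion, near a boundary point $\Omega$ is the region $\{x_n>\omega(x')\}$ for a Lipschitz function $\omega$ with $\omega(0)=0$. On a small ball $B$ centred at the origin define $\Psi(y)=(y',\omega(y')+|y_n|)$. This map is bi-Lipschitz on each half-ball, with $|\det D\Psi|=1$.

\begin{lem}\label{lem:reflection}
The map $\widetilde u(y,t)=u(\Psi(y),t)$ is a renormalised solution in $B\times(0,\infty)$, with the same $R$ and with coefficients satisfying \ref{H1} for a constant depending on $\Lambda$ and $\Omega$.
\end{lem}

\begin{proof}
The required bounds on $\sqrt{\widetilde u_i}$ are preserved under bi-Lipschitz maps and even reflection. Given $\phi\in\CC^\infty_c(B\times(0,\infty))$, we test \eqref{eq:ren} for $u$ with
\[
  \phi(x',x_n-\omega(x'),t)+\phi(x',\omega(x')-x_n,t).
\]
This function is Lipschitz, so it is allowed by approximation. Changing variables on each half-ball gives \eqref{eq:ren} for $\widetilde u$, with the coefficients
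\[
  \widetilde A_i(y,t)=D\Psi(y)^{-1}A_i(\Psi(y),t)\,D\Psi(y)^{-T}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eventual}]
Choose finitely many balls $B^k$ and maps $\Psi_k$, which are either as above or equal to the identity on an interior ball, such that the sets $\Psi_k(\frac12B^k)$ cover $\overline\Omega$. Let $r_0$ be half of the smallest radius. Part \ref{it:i} follows by applying Theorem \ref{thm:partial} to each $\widetilde u_k=u(\Psi_k(\cdot),\cdot)$, since Lipschitz maps in the space variable preserve $\cP^s$-null sets.

We claim that for all $M_1,\tau>0$ there are $\delta_1,M_2>0$, independent of $u$, with the following property. If $t_0>\tau$ and
\begin{equation}\label{eq:window}
  \int_{t_0-\tau}^{t_0+\tau}\int_\Omega(|u|-M_1)_+\,\d x\,\d t\le\delta_1,
\end{equation}
then $|u|\le M_2$ almost everywhere in $\Omega\times I$ for an open interval $I$ containing $t_0$. Indeed, let $M=\max\{M_0,M_1+1\}$, with $M_0$ as in Theorem \ref{thm:eps} for the reflected systems. Choose $r\le\min\{r_0,\sqrt\tau\}$ such that the second condition in \eqref{eq:criterion} holds, and put $\delta_1=\frac12|Q_r|$. Each $\Psi_k$ is at most two-to-one, with Jacobian of modulus one. So \eqref{eq:window} implies
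\[
  \dashint_{Q_r(y,t_0)}|\widetilde u_k|\le M_1+1\qquad\text{for all }y\in\tfrac12B^k,
\]
and the claim follows from Theorem \ref{thm:eps}.

Let $C_\mu=\sum_ie^{1-\mu_i}$, so that $|v|\le\cE(v)+C_\mu$. Then \ref{it:iii} follows from the claim with $M_1=C_\mu$ and $\delta=\delta_1/(2\tau)$.

For \ref{it:ii}, we use Lemma \ref{lem:chain} with $H=\cE$, $k=0$ and test functions depending only on $t$. For almost all $0<t_1<t$ this gives
\[
  \int_\Omega\cE(u(x,t))\,\d x+\frac4\Lambda\int_{t_1}^t\int_\Omega\cD\le\int_\Omega\cE(u(x,t_1))\,\d x<\infty .
\]
Fixing $t_1$, we deduce that $\cD$ is integrable on $\Omega\times(t_1,\infty)$, and that $\dashint_\Omega|u(x,t)|\,\d x\le m$ for some $m$ and almost every $t>t_1$. Writing $s_i(t)=\dashint_\Omega\sqrt{u_i}\,\d x$, we have $\sum_is_i^2\le m$, and therefore
\[
  |u|\le2m+2\sum_i|\sqrt{u_i}-s_i|^2 .
\]
By the Poincar\'e inequality on $\Omega$,
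\[
  \int_{t_0-1}^{t_0+1}\int_\Omega(|u|-2m)_+\le C\int_{t_0-1}^{t_0+1}\int_\Omega\cD\longrightarrow0\qquad\text{as }t_0\to\infty .
\]
Hence \eqref{eq:window} holds with $M_1=2m$ and $\tau=1$ for all large $t_0$, and the claim gives \ref{it:ii}.
\end{proof}

\begin{rem}
The singular times of $u$ form a bounded, relatively closed subset of $(0,\infty)$, and this set is $\mathcal H^{s/2}$-null whenever $\cP^s(\Sigma)=0$. By Theorem \ref{thm:eventual}\ref{it:i} it therefore has Lebesgue measure zero for polynomial rates of any order if $n\le2$. The same is true if $n=3$ for cubic reactions which conserve the number of molecules, such as $X_1+2X_2\rightleftharpoons X_3+2X_4$.

Also, by Theorem \ref{thm:eventual}\ref{it:ii}, Lemma \ref{lem:reflection} and the linear theory, $u$ is uniformly H\"older continuous on $\overline\Omega\times[T_*+1,\infty)$. Convergence to equilibrium in $\LL^1$, as established in \cite{FT18}, thus improves to uniform convergence.
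\end{rem}

\end{document}
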